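# Longest Queue Drop is asymptotically optimal for shared-memory switches

Claude

*Autonomous unpublished manuscript*

## Abstract

Longest Queue Drop (LQD) is the standard policy for a switch whose $N$ output queues share a buffer of $B$ packets. We prove that it is essentially the best online policy. For every $N$ and $B$, fractional LQD has exactly the optimal competitive ratio among fractional online algorithms. Ordinary LQD, with any tie-breaking, is within a factor $1+N/B$ of every online algorithm, even a randomized one.

The same method gives a short proof that LQD is $e/(e-1)$-competitive for all $N$ and $B$, improving the upper bound from $1.6837$ to $1.5820$. We also show that no online algorithm, even a randomized one, has ratio below $1.5422$ for all $N$ and $B$. In particular, LQD is not $3/2$-competitive. If the buffer capacity may vary with time, the optimal ratio is exactly $e/(e-1)$, and LQD attains it.

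## 1. Introduction

A shared-memory switch has $N$ queues and room for $B$ packets in total. In each step, any number of packets arrive, each for a specified queue. The algorithm discards arriving or stored packets until at most $B$ remain. Then every nonempty queue transmits one packet. The goal is to transmit as many packets as possible.

LQD [13] discards a packet only when it must, and always from a longest queue. *Fractional LQD* [4] treats packets as divisible. On an overflow it truncates all queues at the common height that exactly fills the buffer.

There are two long-standing questions about this model [3, 7]: how good is LQD, and can another online algorithm do better?

### Previous results

Hahne, Kesselman and Mansour [8], in a paper later extended with Aiello [1], placed the competitive ratio of LQD in $[\sqrt2,2]$. They also proved a lower bound of $4/3$ for all deterministic algorithms. Bochkov, Davydow, Gaevoy and Nikolenko [4] raised the lower bounds to $1.4454$ for LQD and $\sqrt2$ for deterministic algorithms.

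Antoniadis, Englert, Matsakis and Veselý [3] gave the upper bound $1.6918$, and noted that randomized algorithms had not been studied. Davydow and Nikolenko [5] repaired a step of that proof and obtained the best bounds to date for LQD, $[1.46929591,\ 1.683652]$. A claimed upper bound of $3/2$ [10] was withdrawn.

### New results

Let $\mathrm{OPT}(a)$ be the offline optimum on an instance $a$. Our main theorem turns every bad instance for LQD into an essentially equally bad instance for all online algorithms.

**Theorem 1.** Fix $N$, $B$, an instance $a$, and a run of LQD or fractional LQD on $a$ with throughput $V$. There is a random instance $a'$, with the same $N$ and $B$, such that $\mathrm{OPT}(a')\ge \mathrm{OPT}(a)$ always, and every online algorithm $A$ satisfies
$$
\mathbb E\,A(a')\le
\begin{cases}
V&\text{for fractional LQD},\\
(1+N/B)\,V&\text{for LQD}.
\end{cases}
$$
The algorithm $A$ may be randomized and fractional.

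For fixed $N$ and $B$, define four ratios:

- $\rho_{\rm LQD}$ is the supremum of $\mathrm{OPT}/\mathrm{LQD}$ over all instances and all ways of breaking ties.
- $\rho_{\rm F}$ is the same supremum for fractional LQD.
- $\rho_{\rm det}$ and $\rho_{\rm rand}$ are the optimal competitive ratios of deterministic and randomized algorithms with indivisible packets. The adversary is oblivious, and an additive constant depending on $N$ and $B$ is allowed.

**Theorem 2 (optimality).** For all $N$ and $B$, no online algorithm, even a randomized fractional one, has competitive ratio below $\rho_{\rm F}$. Moreover,
$$
\Bigl(1-\frac1{\sqrt B}\Bigr)\rho_{\rm rand}\ \le\ \rho_{\rm F}\ \le\ \rho_{\rm rand}\ \le\ \rho_{\rm det}\ \le\ \rho_{\rm LQD}\ \le\ \Bigl(1+\frac NB\Bigr)\rho_{\rm F}.
$$

Thus, as $B/N\to\infty$, LQD is optimal and randomization does not help. The first inequality comes from a randomized rounding of fractional LQD. That algorithm is optimal as $B\to\infty$, uniformly in $N$.

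**Theorem 3 (upper bound).** On every instance and with any tie-breaking,
$$\mathrm{OPT}\le \frac e{e-1}\,\mathrm{LQD}.$$
This holds even if the capacity is an arbitrary positive integer $B_t$ in each step $t$.

**Theorem 4 (lower bounds).** Let $c^*=1.54221\ldots$ be the unique root $c>1$ of
$$c\ln c-(c-1)\ln(c-1)=1.$$

(a) For $N\ge2$ and $B\ge N^2$, we have $\rho_{\rm rand}\ge c^*-O(1/\log N)$.

(b) With time-varying capacities and unrestricted $N$, no randomized online algorithm has ratio below $e/(e-1)$, even if it knows the capacities in advance.

For a fixed-size buffer, in the worst case over $N$ and $B$, the bounds change as follows.

| | Previously | This paper |
|---|---|---|
| Upper bound for LQD | 1.6837 [5] | 1.5820 |
| Lower bound for LQD | 1.4692 [5] | 1.5422 |
| Lower bound, all deterministic algorithms | 1.4142 [4] | 1.5422 |
| Lower bound, all randomized algorithms | not studied | 1.5422 |

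We do not determine the exact constant for a fixed-size buffer. All proofs are self-contained and use no computer verification.

### Method and credit

We read a run of LQD backwards and assign a price to buffer space in each step. We also give certain queues unlimited arrivals. At these prices, LQD is a best response among policies that treat those queues symmetrically. Random relabeling forces every online algorithm to be symmetric in expectation, which gives Theorem 1. Comparing LQD with symmetric threshold policies gives Theorem 3.

Queues with unlimited arrivals appear in the constructions of [4, 5], and [5] uses relabeling to compare tie-breaking rules. Random relabeling and the triangular instance behind Theorem 4(b) go back to Karp, Vazirani and Vazirani [9]. The final integration in Section 5 is familiar from primal–dual analyses of matching [6] and from first-price auctions [12]. Section 7 uses randomized rounding [11]. Banerjee, Deo-Campo Vuong and Kleinberg [2] prove a minimax theorem in a similar spirit for water-filling in a different model, online allocation with accumulating loads.

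## 2. Preliminaries

An instance specifies nonnegative integer arrivals $a_q(t)$ for queues $q=1,\dots,N$ and steps $t=1,\dots,T$. Throughput is counted through step $T$. With fixed capacity we put $B_t=B$ and end every instance with $B$ steps without arrivals, so that all buffers drain.

A **trajectory** for $a$ is an array of real numbers with $z_q(0)=0$ and
$$
0\le z_q(t)\le (z_q(t-1)-1)^++a_q(t).
$$
Here $z_q(t)$ is the length of queue $q$ just before transmission in step $t$. The throughput is
$$
\operatorname{val}(z)=\sum_{t,q}\min\{z_q(t),1\}.
$$
A trajectory is **feasible** if $\sum_q z_q(t)\le B_t$ for every $t$. Fractional algorithms produce feasible trajectories, and ordinary algorithms produce integral ones. Our proofs also use trajectories that are not feasible.

Let $x$ be a run of LQD or fractional LQD. Let $D_t$ be the set of queues from which it discards in step $t$, and put $W_t=\max_qx_q(t)$. We use only the following facts.

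- If $q\notin D_t$, then $x_q(t)=(x_q(t-1)-1)^++a_q(t)$.
- If $D_t\ne\emptyset$, then $\sum_qx_q(t)=B_t$.
- If $q\in D_t$, then $x_q(t)=W_t$ for fractional LQD, and $x_q(t)\in\{W_t-1,W_t\}$ for LQD.

These facts hold whether a step's arrivals are processed together or one at a time.

For a single queue with arrivals $a(t)$ and caps $w_t\ge0$, the **greedy trajectory** is
$$g(0)=0,\qquad g(t)=\min\{(g(t-1)-1)^++a(t),\ w_t\}.$$
It transmits at least as much as any schedule that obeys the same caps.

**Lemma 5.** Suppose $h(0)=s(0)=0$ and, for every $t\geq 1$,
$$0\le s(t)\le\min\{h(t),1\},\qquad h(t)\le\min\{h(t-1)-s(t-1)+a(t),\ w_t\}.$$
Then $\sum_t\min\{g(t),1\}\ge\sum_ts(t)$.

*Proof.* Put $C_t=\sum_{r<t}\min\{g(r),1\}$ and $C'_t=\sum_{r<t}s(r)$. We show by induction that $C_t\ge C_t'$ and $C_t+g(t)\ge C'_t+h(t)$. Both hold at $t=0$. If they hold at $t$, then
$$C_{t+1}=\min\{C_t+1,\ C_t+g(t)\}\ge C'_t+s(t)=C'_{t+1},$$
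and
$$C_{t+1}+g(t+1)=\min\{C_t+g(t)+a(t+1),\ C_{t+1}+w_{t+1}\}\ge C'_{t+1}+h(t+1).\qquad\square$$

## 3. Prices for buffer space

Fix an instance $a$ and a run $x$ of LQD or fractional LQD. Put $\mu_q(T+1)=0$. For $t=T,T-1,\dots,1$, make the following definitions.

1. Set $\theta_q(t)=1$ if $x_q(t)<1$, and $\theta_q(t)=\mu_q(t+1)$ otherwise.
2. If $D_t=\emptyset$, set $S_t=\emptyset$ and $p_t=0$. Otherwise, among all sets of queues containing $D_t$, let $S_t$ be one on which the average of $\theta_q(t)$ is smallest. Let $p_t$ be that average.
3. Set $\mu_q(t)=0$ for $q\in S_t$, and $\mu_q(t)=\theta_q(t)-p_t$ for $q\notin S_t$.

Informally, $p_t$ is the rent for one buffer cell in step $t$, and $\theta_q(t)$ is the value of one more packet in queue $q$ once that rent is paid.

The choice of $S_t$ gives
$$
\sum_{q\in S_t}(\theta_q(t)-p_t)=0,\qquad\text{and}\qquad
\theta_q(t)\le p_t\ \text{ for }q\in S_t\setminus D_t. \tag{1}
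$$
Indeed, removing a queue that violated the inequality would lower the average. Likewise $\theta_q(t)\ge p_t$ for $q\notin S_t$, since otherwise adding $q$ would lower the average. By backward induction, all the numbers $\theta_q(t)$, $\mu_q(t)$ and $p_t$ lie in $[0,1]$.

Define the **saturated instance** by
$$\bar a_q(t)=\begin{cases}\infty&q\in S_t,\\ a_q(t)&q\notin S_t.\end{cases}$$
Every trajectory for $a$ is a trajectory for $\bar a$. For feasible trajectories, $\infty$ may be replaced by $B_t$.

Define the **profit** of a trajectory as its throughput minus its rent:
$$L(z)=\operatorname{val}(z)-\sum_tp_t\sum_qz_q(t).$$
The buffer of $x$ is full whenever $p_t>0$, so
$$\operatorname{val}(x)=L(x)+\sum_tp_tB_t. \tag{2}$$

**Lemma 6.** Every trajectory $z$ for $\bar a$, feasible or not, satisfies
$$
L(z)-L(x)\le\sum_t\sum_{q\in S_t}(\theta_q(t)-p_t)\,(z_q(t)-x_q(t)).
$$

*Proof.* Fix $q$ and omit it from the notation. Put
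$$\delta(t)=(z(t-1)-1)^+-(x(t-1)-1)^+.$$
The function $u\mapsto\min\{u,1\}+\mu(t+1)(u-1)^+$ is concave, and $\theta(t)$ is a supergradient at $x(t)$. Hence
$$
\begin{aligned}
&\min\{z(t),1\}-\min\{x(t),1\}-p_t(z(t)-x(t))+\mu(t+1)\delta(t+1)\\
&\qquad\le(\theta(t)-p_t)(z(t)-x(t)).
\end{aligned}
$$
If $q\notin S_t$, then $x$ accepts all arrivals, and $z$ has the same arrivals. So $z(t)-x(t)\le\delta(t)$, and the right side is at most $\mu(t)\delta(t)$. If $q\in S_t$, then $\mu(t)=0$. In both cases the right side is at most
$$\mu(t)\delta(t)+\mathbf 1[q\in S_t]\,(\theta(t)-p_t)(z(t)-x(t)).$$
Sum over $t$. The terms $\mu\delta$ cancel, since $\delta(1)=0$ and $\mu(T+1)=0$. Then sum over $q$. $\square$

When $x$ is a run of ordinary LQD, we record its tie-breaking by the sets
$$U_t=\{q\in S_t:\ x_q(t)=W_t\}.$$
These queues are nonempty in $x$, so $|U_t|\le B_t$. Call a trajectory $z$ for $\bar a$ **balanced** if, for each $t$, the number $z_q(t)-\mathbf 1[q\in U_t]$ is the same for all $q\in S_t$.

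**Lemma 7.** If $x$ is a run of ordinary LQD, then $L(z)\le L(x)$ for every balanced $z$. Also, $\sum_tp_tB_t\le\operatorname{val}(x)$.

*Proof.* By (1), the inner sum in Lemma 6 is unchanged when a constant is added to all $z_q(t)$ with $q\in S_t$. It therefore equals
$$\sum_{q\in S_t}(\theta_q(t)-p_t)\bigl(W_t-1+\mathbf 1[q\in U_t]-x_q(t)\bigr).$$
For $q\in D_t$, the second factor is zero. For $q\in S_t\setminus D_t$, the second factor is nonnegative and the first is nonpositive. This proves the first claim.

The trajectory $z_q(t)=\mathbf 1[q\in U_t]$ is balanced and has profit $\sum_t(1-p_t)|U_t|\ge0$. Thus $L(x)\ge0$, and (2) gives the second claim. $\square$

## 4. Optimality

### Proof of Theorem 1

Think of the queue names in $\bar a$ as *roles*, which we assign to physical queues. For each $t$, independently choose a uniformly random permutation $\pi_t$ of $S_t$, extended by the identity outside $S_t$. Put
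$$\sigma_1=\mathrm{id},\qquad \sigma_{t+1}=\sigma_t\circ\pi_t.$$
In step $t$ of $a'$, physical queue $\sigma_t(q)$ receives $B$ packets if $q\in S_t$, and $a_q(t)$ packets otherwise. Thus the queues saturated in a step have their roles shuffled after that step. Steps without arrivals in $a$ have $S_t=\emptyset$, so they have no arrivals in $a'$.

Given physical queue lengths $Z$, define
$$z_q(t)=Z_{\sigma_{t+1}(q)}(t).$$
Then $Z$ is a feasible trajectory for $a'$ if and only if $z$ is a feasible trajectory for $\bar a$. To see this, note that for $q\notin S_t$ we have $\sigma_{t+1}(q)=\sigma_t(q)$. So $z_q(t-1)$ and $z_q(t)$ refer to the same physical queue, and the arrival constraints coincide. On the saturated queues, both systems impose only nonnegativity and the capacity constraint.

This correspondence preserves throughput and integrality. Hence, for every outcome,
$$\mathrm{OPT}(a')=\mathrm{OPT}(\bar a)\ge\mathrm{OPT}(a).$$

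Now let $Z$ be produced by an online algorithm $A$. The vector $Z(t)$ and the map $\sigma_t$ depend only on the algorithm's coins and on $\pi_1,\dots,\pi_{t-1}$. They are independent of $\pi_t$. Therefore $\mathbb E\,z_q(t)$ is the same for all $q\in S_t$.

Take expectations in Lemma 6. By (1), we may replace this common expectation by $W_t$. Feasibility gives $\operatorname{val}(z)\le L(z)+B\sum_tp_t$, so (2) yields
$$
\mathbb E\,A(a')\le \operatorname{val}(x)+\sum_t\sum_{q\in S_t}(\theta_q(t)-p_t)(W_t-x_q(t)). \tag{3}
$$
The terms with $q\in S_t\setminus D_t$ are nonpositive by (1).

For fractional LQD, the terms with $q\in D_t$ vanish, which proves the first case.

For LQD, each term with $q\in D_t$ is at most $\theta_q(t)$. The double sum is therefore at most
$$\sum_t\sum_{q\in S_t}\theta_q(t)=\sum_t|S_t|\,p_t\le N\sum_tp_t\le\frac NB\operatorname{val}(x),$$
by Lemma 7. $\square$

### Proof of Theorem 2, except for its first inequality

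Write $F(a)$ for the throughput of fractional LQD. Suppose an online algorithm $A$ satisfies $\mathrm{OPT}\le c\,\mathbb EA+K$ on all instances. Apply Theorem 1 to $m$ consecutive copies of $a$. This gives
$$m\,\mathrm{OPT}(a)\le c\,mF(a)+K.$$
Letting $m\to\infty$ shows that $c\ge\rho_{\rm F}$.

The inequalities $\rho_{\rm rand}\le\rho_{\rm det}\le\rho_{\rm LQD}$ are immediate. Finally, apply Theorem 1 to a run $x$ of LQD, taking $A$ to be fractional LQD:
$$\mathrm{OPT}(a)\le\mathbb E\,\mathrm{OPT}(a')\le\rho_{\rm F}\,\mathbb EF(a')\le\rho_{\rm F}\,(1+N/B)\operatorname{val}(x).\qquad\square$$

The first inequality is proved in Section 7.

## 5. The upper bound: proof of Theorem 3

Let $x$ be a run of LQD, with the prices of Section 3. Write
$$p[r,s]=\sum_{t=r}^sp_t,\qquad R=\sum_tp_t|U_t|.$$
A packet that arrives in step $r$ and is transmitted in step $s$ is *present* in steps $r,\dots,s$, and its *rent* is $p[r,s]$.

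### Step 1: prepare the offline solution

Let $\mathcal P$ be the set of packets transmitted by an optimal solution for $a$, each with its arrival and transmission steps. We modify $\mathcal P$ using the extra arrivals of $\bar a$.

For each $t$ and $q\in U_t$, insert a *special* packet that arrives at $q$ in step $t$ and is transmitted in that step. If another packet of $\mathcal P$ is transmitted from $q$ in step $t$, delete it. Otherwise, if more than $B_t$ packets are now present in step $t$, delete a nonspecial one among them. One exists because $|U_t|\le B_t$.

Each insertion causes at most one deletion, so at the end $|\mathcal P|\ge\mathrm{OPT}(a)$. Packets of the same queue have distinct transmission steps, and at most $B_t$ packets are present in step $t$.

For $i\in\mathcal P$, let $\xi_i$ be its rent if it is nonspecial, and $0$ if it is special. The total rent is at most $\sum_tp_tB_t$, and the special packets account for $R$ of it. Hence
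$$\sum_{i\in\mathcal P}\xi_i\le\sum_tp_tB_t-R. \tag{4}$$
Let $n(\xi)=|\{i\in\mathcal P:\xi_i\le\xi\}|$.

### Step 2: compare with a threshold policy

We claim that
$$(1-\xi)\,n(\xi)\le L(x)+R\qquad\text{for every }\xi\in[0,1). \tag{5}$$

Fix $\xi$ and put
$$w_t=\bigl|\{s\in\{t,\dots,T\}:\ p[t,s]\le\xi\}\bigr|.$$
Let $g$ be the trajectory for $\bar a$ that is greedy with caps $w_t$ in every queue.

*The rent of $g$.* We have $w_{t+1}\ge w_t-1$, so $g$ never needs to discard a packet that it has admitted. Serve its queues in first-in-first-out order. A packet admitted in step $t$ then leaves by step $t+w_t-1$, and its rent is at most $\xi$. Thus
$$\sum_tp_t\sum_qg_q(t)\le\xi\operatorname{val}(g). \tag{6}$$

*The throughput of $g$.* Consider the packets of $\mathcal P$ whose rent is at most $\xi$. Those present in a given queue in step $t$ have distinct transmission steps $s\ge t$ with $p[t,s]\le\xi$. So there are at most $w_t$ of them. By Lemma 5, $\operatorname{val}(g)$ is at least the number of packets in $\mathcal P$ with rent at most $\xi$.

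The only other packets counted by $n(\xi)$ are the special packets in steps with $p_t>\xi$. Hence
$$\operatorname{val}(g)\ge n(\xi)-\sum_{t:\,p_t>\xi}|U_t|. \tag{7}$$

*A balanced trajectory.* Put $z_q(t)=g_q(t)+\mathbf 1[q\in U_t]$. This is a trajectory for $\bar a$, because we add packets only where arrivals are unlimited. It is balanced, because $g_q(t)=w_t$ for all $q\in S_t$.

If $p_t>\xi$, then $w_t=0$, so $z$ transmits $|U_t|$ more packets than $g$ in that step. In every other step it transmits at least as many as $g$. Thus (7) gives $\operatorname{val}(z)\ge n(\xi)$. By Lemma 7 and (6),
$$L(x)\ge L(z)\ge\operatorname{val}(z)-\xi\operatorname{val}(g)-R\ge(1-\xi)\,n(\xi)-R.$$
This proves (5).

### Step 3: integrate

Let $\alpha=1-1/e$, so that $\int_0^\alpha d\xi/(1-\xi)=1$. By (5),
$$
\alpha|\mathcal P|-\sum_i\xi_i\ \le\ \sum_i(\alpha-\xi_i)^+\ =\ \int_0^\alpha n(\xi)\,d\xi\ \le\ L(x)+R.
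$$
Adding (4) cancels $R$. By (2),
$$\alpha\,\mathrm{OPT}(a)\le L(x)+\sum_tp_tB_t=\operatorname{val}(x).\qquad\square$$

## 6. The lower bounds: proof of Theorem 4

In each part we give a distribution over instances and bound the expected throughput of an arbitrary online algorithm. All buffers are empty at the end of each instance, so repeating independent copies removes any additive constant.

### Part (a): fixed capacity

Put $b=1/(c^*-1)$. Then $c^*=(b+1)/b$, and the equation defining $c^*$ becomes
$$(b+1)\ln(b+1)-b=b\ln b. \tag{8}$$
Set
$$M=\frac{B-N}{b\ln b},\qquad d_j=\lceil M/j\rceil\quad(1\le j\le N).$$
Since $B\ge N^2$ and $N\ge2$, both $B$ and $N^2$ are $O(M)$.

Rank the queues uniformly at random. The queue of rank $j$ receives $B$ packets in each of steps $1,\dots,d_j$, and nothing afterwards.

**Offline.** Let $m_j=\lfloor(b+1)M/(j+1)\rfloor$. Give rank $j$ length $1$ in steps $t<d_j$, and length $(m_j-t+1)^+$ in steps $t\ge d_j$.

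If $t\ge d_j$, then $j\ge M/t$. The occupancy in step $t$ is therefore at most
$$
\begin{aligned}
N+\sum_{j\ge M/t}\Bigl(\frac{(b+1)M}{j+1}-t\Bigr)^+
&\le N+\int_{M/t}^{(b+1)M/t}\Bigl(\frac{(b+1)M}{u}-t\Bigr)du\\
&=N+M\bigl((b+1)\ln(b+1)-b\bigr)=B,
\end{aligned}
$$
using (8). So this is a feasible trajectory. Rank $j$ transmits at least $m_j$ packets, which gives
$$\mathrm{OPT}\ge(b+1)M\ln N-O(M). \tag{9}$$

**Online.** Let $f_j$ be $d_j$ plus the expected number of packets that rank $j$ transmits after step $d_j$. The expected throughput is at most $\sum_jf_j$.

Fix $n$ and consider step $d_n$. Each rank $j\ge n$ receives nothing later, so its expected length in this step is at least $f_j-d_n$. Ranks $1,\dots,n$ have had identical arrivals through this step. Since the ranking is uniform, they have equal expected lengths. The capacity constraint therefore gives
$$nf_n+\sum_{j=n+1}^kf_j\le B+k\,d_n\qquad(n\le k\le N). \tag{10}$$
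Taking $k=n$ shows that $f_n=O(M/n)$.

Now take $k=\min\{N,\lfloor bn\rfloor\}$. The right side of (10) is at most
$$B+bM+N=b(1+\ln b)M+2N.$$
Divide (10) by $n$ and sum over $n=1,\dots,N$. The coefficient of $f_j$ on the left is
$$
1+\sum_{n=\lceil j/b\rceil}^{j-1}\frac1n\ \ge\ 1+\ln\frac{j}{\lceil j/b\rceil}\ \ge\ 1+\ln b-\frac bj.
$$
Since $\sum_jf_j/j=O(M)$ and $N\ln N=O(M)$, we obtain
$$(1+\ln b)\sum_jf_j\le b(1+\ln b)M\ln N+O(M).$$
The expected online throughput is thus at most $bM\ln N+O(M)$. With (9), the ratio is at least $(b+1)/b-O(1/\log N)$. $\square$

### Part (b): varying capacity

Let $N\ge3$ and $T=N^2$. Set
$$B_t=T\min\{t,N\}\quad(t<T),\qquad B_T=1.$$
Rank the queues uniformly at random. Rank $j$ receives $NT$ packets in each of steps $1,\dots,j$.

Offline, admit $T-j$ packets to rank $j$ in step $j$, and nothing else. This is feasible, so $\mathrm{OPT}\ge N(T-N)$.

For an online algorithm, let $v_j\le T$ be the expected number of packets that rank $j$ transmits after step $N$. In step $t\le N$, each rank $j\le t$ has expected length at least $v_j$. Ranks $t,\dots,N$ have equal expected lengths. Thus
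$$(N-t)v_t\le\Delta_t,\qquad\text{where }\ \Delta_t=tT-\sum_{j\le t}v_j.$$
Since $\Delta_t=\Delta_{t-1}+T-v_t$, for $t<N$ this implies
$$\frac{\Delta_t}{N-t}\ge\frac{\Delta_{t-1}}{N-t+1}+\frac T{N-t+1}.$$
Sum these inequalities up to $t=N-\lfloor N/e\rfloor$ to get
$$\Delta_t\ge T(N-t)\sum_{j=N-t+1}^N\frac1j=\Bigl(\frac1e-o(1)\Bigr)NT.$$
The expected throughput is at most
$$N^2+\sum_jv_j\le N^2+NT-\Delta_t\le(1-1/e+o(1))\,NT.$$
Let $N\to\infty$. $\square$

## 7. Rounding fractional LQD

It remains to prove the first inequality of Theorem 2. It follows from the next lemma.

**Lemma 8.** There is a randomized online algorithm with indivisible packets whose expected throughput on every instance $a$ is at least $(1-1/\sqrt B)\,F(a)$.

*Proof.* Let $x$ be the run of fractional LQD, and put $\varepsilon=1/(2\sqrt B)$. Let $y_q$ be the greedy trajectory with caps $(1-\varepsilon)x_q(t)$. Both $x$ and $y$ can be computed online. Apply Lemma 5 with $h=(1-\varepsilon)x_q$ and $s=(1-\varepsilon)\min\{x_q,1\}$. This gives
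$$\operatorname{val}(y)\ge(1-\varepsilon)F(a).$$

At the start, choose independent uniform numbers $u_q\in[0,1)$. Put $Y_q(t)=\lfloor y_q(t)+u_q\rfloor$. The map $v\mapsto\lfloor v+u_q\rfloor$ is monotone, and commutes with adding an integer and with $v\mapsto(v-1)^+$. So $Y$ is an integral trajectory for $a$. Moreover,
$$
\mathbb EY_q(t)=y_q(t),\qquad
\mathbb E\min\{Y_q(t),1\}=\min\{y_q(t),1\},\qquad
\operatorname{Var}Y_q(t)\le\min\{y_q(t),1\}.
$$

The occupancy $Q_t=\sum_qY_q(t)$ has mean at most $B-\varepsilon B$. Use the inequality $(v-\delta)^+\le v^2/(4\delta)$ with $v=Q_t-\mathbb EQ_t$ and $\delta=\varepsilon B$:
$$\mathbb E(Q_t-B)^+\le\frac{\operatorname{Var}Q_t}{4\varepsilon B}\le\varepsilon\sum_q\min\{y_q(t),1\}.$$

In step $t$, the algorithm takes all arrivals and trims each queue $q$ to length at most $Y_q(t)$. It then makes arbitrary extra discards until the packets fit. At most $(Q_t-B)^+$ extra discards are needed.

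Consider the number of packets by which a real queue is shorter than its counterpart in $Y$. Taking arrivals and trimming does not increase this deficit. An extra discard increases it by one. Each transmission that $Y$ makes and the algorithm misses decreases it by one. Hence there are no more missed transmissions than extra discards. The expected throughput is at least
$$(1-\varepsilon)\operatorname{val}(y)\ge(1-\varepsilon)^2F(a)\ge(1-1/\sqrt B)F(a).\qquad\square$$

## 8. What remains open

For large buffers, Theorem 2 reduces the optimal randomized ratio to the ratio of one explicit algorithm, fractional LQD. Its worst-case value lies in $[1.5422,\ 1.5820]$, and we conjecture that it equals $c^*$. By Theorem 4(b), any upper bound below $e/(e-1)$ must use the fact that the capacity is constant.

We have also not shown that ordinary LQD is optimal among deterministic algorithms when $N$ is comparable to, or larger than, $B$.

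## References

1. W. Aiello, A. Kesselman, Y. Mansour. Competitive buffer management for shared-memory switches. *ACM Trans. Algorithms* 5(1), 2008.
2. S. Banerjee, R. N. Deo-Campo Vuong, R. Kleinberg. Water-filling is universally minimax optimal. arXiv:2603.26893, 2026. See also arXiv:2612.04735.
3. A. Antoniadis, M. Englert, N. Matsakis, P. Veselý. Breaking the barrier of 2 for the competitiveness of Longest Queue Drop. *ACM Trans. Algorithms* 20(4), 2024.
4. I. Bochkov, A. Davydow, N. Gaevoy, S. I. Nikolenko. New competitiveness bounds for the shared memory switch. arXiv:1907.04399, 2019.
5. A. Davydow, S. Nikolenko. New bounds on the competitive ratio of Longest Queue Drop: $1.46929591\le\mathrm{CR(LQD)}\le1.683652$. arXiv:2609.19157, 2026.
6. N. R. Devanur, K. Jain, R. D. Kleinberg. Randomized primal-dual analysis of RANKING for online bipartite matching. *SODA*, 2013.
7. M. H. Goldwasser. A survey of buffer management policies for packet switches. *SIGACT News* 41(1), 2010.
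8. E. L. Hahne, A. Kesselman, Y. Mansour. Competitive buffer management for shared-memory switches. *SPAA*, 2001.
9. R. M. Karp, U. V. Vazirani, V. V. Vazirani. An optimal algorithm for on-line bipartite matching. *STOC*, 1990.
10. N. Matsakis. The Longest Queue Drop policy for shared-memory switches is 1.5-competitive. arXiv:1207.1141, 2012 (withdrawn).
11. P. Raghavan, C. D. Thompson. Randomized rounding: a technique for provably good algorithms and algorithmic proofs. *Combinatorica* 7(4), 1987.
12. V. Syrgkanis, É. Tardos. Composable and efficient mechanisms. *STOC*, 2013.
13. S. X. Wei, E. J. Coyle, M.-T. T. Hsiao. An optimal buffer management policy for high-performance packet switching. *GLOBECOM*, 1991.
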